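\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hilb}{Hilb}

\title[The variational Hodge conjecture]{The variational Hodge conjecture over complete rationally connected bases}
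\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grothendieck's variational Hodge conjecture predicts that, in a smooth projective family, a flat cohomology class which is algebraic on one fibre is algebraic on all of them. We prove it for every smooth projective family over $\bP^1$, and more generally over any smooth projective rationally connected variety, with no hypothesis on the fibres or on the cycle. It follows that the homological motive of the total space is the tensor product of those of the base and a fibre. The proof constructs algebraic correspondences between fibres from virtual classes of spaces of sections, and uses the theorem of Seidel, Lalonde--McDuff--Polterovich and McDuff to show that their generating series is invertible.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In his paper on algebraic de Rham cohomology, Grothendieck \cite{Grothendieck} considered what happens to the class of an algebraic cycle when the ambient variety is deformed. We work over $\bC$ and take cohomology with rational coefficients unless otherwise indicated. A class on a smooth variety is \emph{algebraic} if it is a $\bQ$-linear combination of classes of subvarieties. For a smooth projective morphism $f\colon X\to S$, the groups $H^{2p}(X_s)$ form a local system $R^{2p}f_*\bQ$, and a global section $\alpha$ of it gives a class $\alpha_s$ on each fibre. A subvariety of one fibre need not deform to the nearby fibres even when its class extends to such a section. Grothendieck predicted that some other cycle will then take its place.

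\begin{conjecture}[{\cite[footnote 13]{Grothendieck}}]\label{conj:VHC}
Let $f\colon X\to S$ be a smooth projective morphism to a smooth connected variety, and let $\alpha\in H^0(S,R^{2p}f_*\bQ)$. If $\alpha_s$ is algebraic for one $s\in S$, then it is algebraic for every $s\in S$.
\end{conjecture}

This is the \emph{variational Hodge conjecture}, one of the central open problems on algebraic cycles. It follows from the Hodge conjecture by Deligne's theorem of the fixed part \cite{Deligne}. Andr\'e \cite{Andre} showed that it also follows from the Lefschetz standard conjecture, by proving its analogue for motivated classes. In the other direction, it implies the Hodge conjecture for abelian varieties; see \cite{Abdulali,Andre}.

For $p=1$, Conjecture~\ref{conj:VHC} is a consequence of the Lefschetz theorem on $(1,1)$-classes. In higher codimension the main tool has been deformation theory. Bloch \cite{Bloch} proved the conjecture for classes of semiregular local complete intersections, and Buchweitz and Flenner \cite{BF} extended this to Chern characters of semiregular sheaves. Markman \cite{Markman} used semiregularity to prove that the Weil classes on abelian fourfolds are algebraic. Bloch, Esnault and Kerz \cite{BEK} studied a formal version of the conjecture in algebraic $K$-theory. These methods either require a good representative of the class or leave an algebraization problem to be solved.

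One can instead impose a condition on the base and allow arbitrary fibres and cycles. The first case is $S=\bP^1$. Here all fibres have the same Hodge structure, but they can vary in moduli. Examples are the projective bundles parametrized by a complete rational curve of stable vector bundles, and general pencils of hyperplane sections of varieties whose dual variety is not a hypersurface. To our knowledge, Conjecture~\ref{conj:VHC} has been open even over this base.

Smooth families over $\bP^1$ have, however, been studied closely in symplectic topology. Seidel \cite{Seidel} discovered that counting holomorphic sections of a Hamiltonian fibration over the sphere gives an invertible operator on the quantum cohomology of the fibre. His construction was developed by Lalonde, McDuff and Polterovich \cite{LMP} and extended to all closed symplectic fibres by McDuff \cite{McDuff}. It implies that the rational cohomology of the total space splits additively. Abouzaid, McLean and Smith \cite{AMS} proved the splitting with integer coefficients, and Bai, Pomerleano and Xu \cite{BPX} obtained cohomological splitting theorems over rationally connected bases. These are the results closest to ours; they concern the cohomology groups rather than the algebraic classes in them.

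We combine the invertibility of Seidel's operator with the fact that Gromov--Witten invariants of projective varieties are given by algebraic correspondences. The latter point of view goes back to Kontsevich--Manin \cite{KM} and Behrend--Manin \cite{BM}, and it underlies the work of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} on birational invariants. Say that a variety $S$ is \emph{chain connected by complete rational curves} if any two of its points lie in a connected finite union of images of morphisms $\bP^1\to S$. Smooth projective rationally connected varieties, and in particular Fano manifolds, have this property \cite{Kollar}.

\begin{theorem}\label{thm:main}
Let $S$ be a smooth quasi-projective variety which is chain connected by complete rational curves, and let $f\colon X\to S$ be a smooth projective morphism with connected fibres. If $\alpha\in H^0(S,R^{2p}f_*\bQ)$ is algebraic on one fibre, then there is an algebraic class $\xi\in H^{2p}(X)$ such that
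\[
\xi|_{X_s}=\alpha_s\qquad\text{for all } s\in S.
\]
In particular, Conjecture~\ref{conj:VHC} holds for $f$.
\end{theorem}

This lifts the rational splitting of cohomology to motives. We write $\fh(V)$ for the motive of a smooth projective variety $V$ modulo homological equivalence, with rational coefficients.

\begin{corollary}\label{cor:motive}
Let $B$ be a smooth projective rationally connected variety, let $f\colon X\to B$ be a smooth projective morphism with connected fibres, and let $Y$ be one of its fibres. For every $b\in B$, parallel transport $H^*(Y)\to H^*(X_b)$ is induced by an algebraic correspondence, and
\[
\fh(X_b)\cong\fh(Y),\qquad \fh(X)\cong \fh(Y)\otimes\fh(B).
\]
Consequently the Hodge conjecture holds for one fibre if and only if it holds for all fibres, and it holds for $X$ if and only if it holds for $Y\times B$. The same is true of the Lefschetz standard conjecture.
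\end{corollary}

Since $S$ need not be proper in Theorem~\ref{thm:main}, we also obtain a Lefschetz theorem for algebraic classes.

\begin{corollary}\label{cor:defect}
Let $V\subset\bP^N$ be a smooth connected projective variety of dimension at least $2$ whose dual variety has codimension at least $2$. Then every algebraic class on a smooth hyperplane section of $V$ is the restriction of an algebraic class on $V$.
\end{corollary}

We do not prove Conjecture~\ref{conj:VHC} in general. The argument needs complete rational curves over which the family is smooth, so it applies neither to the affine line nor to curves of positive genus. It also does not decide whether the isomorphisms of Corollary~\ref{cor:motive} hold for Chow motives.

\section{Proof of Theorem~\ref{thm:main}}

For a smooth variety $V$, let
\[
A(V)\subset H^{\even}(V)
\]
be the $\bQ$-span of the classes of subvarieties of all codimensions. Algebraic classes are preserved by cup products, by pullbacks, and by pushforwards along proper morphisms of smooth varieties \cite[Chapter~19]{Fulton}. The main step is to show that $\dim_\bQ A(X_s)$ is constant in a smooth family over $\bP^1$. All codimensions have to be taken together, because the correspondences we use do not preserve degree.

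We begin with a standard spreading argument, which treats very general fibres.

\begin{lemma}\label{lem:spread}
Let $f\colon X\to S$ be a smooth projective morphism to a smooth connected quasi-projective variety. There is a point $t\in S$ with the following property. For every $p$ and every $\alpha\in H^0(S,R^{2p}f_*\bQ)$ with $\alpha_t$ algebraic, there is an algebraic class $\xi\in H^{2p}(X)$ with $\xi|_{X_s}=\alpha_s$ for all $s\in S$.
\end{lemma}

\begin{proof}
The fibre powers of $\Hilb(X/S)$ over $S$ have countably many irreducible components in total, and each component is projective over $S$. Choose $t$ outside the images of all components that do not surject onto $S$. This is possible since $\bC$ is uncountable.

Write $\alpha_t=\sum_{i=1}^r c_i[Z_i]$, where $c_i\in\bQ$ and the $Z_i\subset X_t$ are subvarieties of codimension $p$. The point $(Z_1,\dots,Z_r)$ lies on a component of the $r$-th fibre power, and this component surjects onto $S$. Let $W$ be a projective resolution of it, with structure map $h\colon W\to S$. On the smooth variety $X_W=X\times_SW$ we have subschemes $\cZ_1,\dots,\cZ_r$, flat over $W$, whose fibres over some $w\in h^{-1}(t)$ are $Z_1,\dots,Z_r$. Consider the algebraic class
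\[
\zeta=\sum_i c_i\ch_p(\cO_{\cZ_i})\in H^{2p}(X_W).
\]
By flatness, its restriction to the fibre over $w$ is $\sum_i c_i\ch_p(\cO_{Z_i})=\alpha_t$. The restrictions of $\zeta$ to the fibres form a section of $h^{-1}R^{2p}f_*\bQ$. Since $W$ is connected, this section is the pullback of $\alpha$.

Let $e=\dim W-\dim S$, let $\eta\in H^2(W)$ be the class of an $h$-ample line bundle, and let $h_X\colon X_W\to X$ be the projection. The class $\xi'=h_{X*}(\zeta\cup\eta^e)$ is algebraic. Take $s\in S$ such that $h$ is smooth over a neighbourhood of $s$. The K\"unneth component of $\zeta|_{X_s\times W_s}$ in $H^{2p}(X_s)\otimes H^0(W_s)$ is $\alpha_s\otimes1$, so
\[
\xi'|_{X_s}=\delta\,\alpha_s,\qquad \delta=\int_{W_s}\eta^e>0.
\]
The section of $R^{2p}f_*\bQ$ defined by $\xi=\xi'/\delta$ therefore agrees with $\alpha$ at one point, and hence everywhere.
\end{proof}

Next we state the two results from Gromov--Witten theory that we use. For a closed symplectic manifold $P$, a class $\beta\in H_2(P,\bZ)$ and $u,v\in H^{\even}(P)$, let $\GW^P_\beta(u,v)\in\bQ$ be the genus zero two-point Gromov--Witten invariant. It depends only on the deformation class of the symplectic form. Let $\Lambda$ be the Novikov field of formal series $\sum_{r\in\bR}c_rT^r$ with $c_r\in\bQ$, where for each $R$ only finitely many $c_r$ with $r\le R$ are non-zero.

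Let $\pi\colon P\to S^2$ be a Hamiltonian fibration whose fibre is a closed connected symplectic manifold $(M,\omega)$. A \emph{section class} is a class $\beta\in H_2(P,\bZ)$ with $\pi_*\beta=[S^2]$. The \emph{coupling class} $\kappa\in H^2(P,\bR)$ is the unique extension of $[\omega]$ whose top power vanishes. The total space has a canonical deformation class of symplectic forms, obtained by adding a large multiple of an area form on $S^2$ to any closed extension of the fibrewise symplectic form.

\begin{theorem}[Seidel, Lalonde--McDuff--Polterovich, McDuff]\label{thm:Seidel}
In this situation, let $i\colon M\to P$ be the inclusion of a fibre. There is an invertible element $\sigma$ of the small quantum cohomology ring $(H^{\even}(M)\otimes\Lambda,\,*)$ such that
\[
\int_M(\sigma*a)\cup b=\sum_{\beta}\GW^P_\beta(i_*a,i_*b)\,T^{\kappa\cdot\beta}
\]
for all $a,b\in H^{\even}(M)$, where $\beta$ runs over the section classes.
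\end{theorem}

This was proved in \cite{Seidel,LMP} under monotonicity assumptions on $M$, and in \cite{McDuff} in general. The formulation above is that of \cite[\S2]{MT}, with the grading variable set equal to $1$.

\begin{theorem}[{Li--Tian \cite{LT}, Siebert \cite{Siebert}}]\label{thm:comparison}
Let $P$ be a smooth projective variety with a K\"ahler form. Then
\[
\GW^P_\beta(u,v)=\int_{[\Mbar_{0,2}(P,\beta)]^{\vir}}\ev_1^*u\cup\ev_2^*v,
\]
where $[\Mbar_{0,2}(P,\beta)]^{\vir}\in\CH_*(\Mbar_{0,2}(P,\beta))_\bQ$ is the algebraic virtual class \cite{Behrend} of the stack of stable maps.
\end{theorem}

\begin{proposition}\label{prop:dimension}
Let $\pi\colon P\to\bP^1$ be a smooth projective morphism with connected fibres. Then $\dim_\bQ A(P_s)$ is independent of $s\in\bP^1$.
\end{proposition}

\begin{proof}
Fix an ample line bundle $L$ on $P$ and points $s,t\in\bP^1$, and let $i_s,i_t$ be the inclusions of the fibres. For $a\in H^{\even}(P_s)$ and $b\in H^{\even}(P_t)$, set
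\[
G_{s,t}(a,b)=\sum_\beta\GW^P_\beta(i_{s*}a,i_{t*}b)\,T^{L\cdot\beta},
\]
where $\beta$ runs over the section classes. Only classes of effective curves contribute, and there are finitely many of these in each degree, so $G_{s,t}(a,b)\in\bQ[[T]]$.

We first show that $G_{s,t}$ is non-degenerate over $\bQ((T))$. Let $\Omega$ be a K\"ahler form in the class $c_1(L)$. It is closed and is symplectic on every fibre, and $\bP^1$ is simply connected, so $\pi$ is a Hamiltonian fibration \cite[Chapter~6]{MS}. If $\omega_{\mathrm{FS}}$ is the Fubini--Study form, then $\Omega+\lambda\pi^*\omega_{\mathrm{FS}}$ is K\"ahler for all $\lambda\ge0$. Thus $\Omega$ lies in the canonical deformation class.

The classes $c_1(L)$ and $\kappa$ have the same restriction to a fibre, so they differ by the pullback of a class in $H^2(\bP^1,\bR)$. Hence there is a constant $c\in\bR$ with $L\cdot\beta=\kappa\cdot\beta+c$ for all section classes $\beta$. By Theorem~\ref{thm:Seidel},
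\[
G_{s,s}(a,b)=T^c\int_{P_s}(\sigma*a)\cup b
\]
with $\sigma$ invertible. By Poincar\'e duality, the matrix of $G_{s,s}$ in a basis of $H^{\even}(P_s)$ has non-zero determinant. If $\tau\colon H^*(P_t)\to H^*(P_s)$ is parallel transport, then $i_{t*}=i_{s*}\circ\tau$. Therefore $G_{s,t}(a,b)=G_{s,s}(a,\tau b)$, and $G_{s,t}$ is non-degenerate too.

We now express $G_{s,t}$ through algebraic correspondences. For $d\ge0$, let
\[
\gamma_d=\sum_{L\cdot\beta=d}(i_s\times i_t)^*(\ev_1,\ev_2)_*[\Mbar_{0,2}(P,\beta)]^{\vir}\in\CH_*(P_s\times P_t)_\bQ,
\]
a finite sum over section classes. Let $\gamma_{d*}\colon H^{\even}(P_s)\to H^{\even}(P_t)$ be the induced map. The projection formula and Theorem~\ref{thm:comparison} give
\[
\int_{P_t}\gamma_{d*}(a)\cup b=\sum_{L\cdot\beta=d}\GW^P_\beta(i_{s*}a,i_{t*}b).
\]
So the $\bQ((T))$-linear map
\[
\Psi=\sum_{d\ge0}T^d\gamma_{d*}\colon H^{\even}(P_s)\otimes\bQ((T))\longrightarrow H^{\even}(P_t)\otimes\bQ((T))
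\]
satisfies $\int_{P_t}\Psi(a)\cup b=G_{s,t}(a,b)$. In particular, $\Psi$ is injective.

Each $\gamma_{d*}$ maps $A(P_s)$ into $A(P_t)$. As $A(P_t)$ is finite-dimensional, a Laurent series with coefficients in $A(P_t)$ lies in $A(P_t)\otimes\bQ((T))$. Thus $\Psi$ restricts to an injection
\[
A(P_s)\otimes\bQ((T))\longrightarrow A(P_t)\otimes\bQ((T)),
\]
and $\dim_\bQ A(P_s)\le\dim_\bQ A(P_t)$. Exchanging $s$ and $t$ gives equality.
\end{proof}

\begin{proposition}\label{prop:line}
Let $\pi\colon P\to\bP^1$ be a smooth projective morphism with connected fibres. Then restriction $A(P)\to A(P_s)$ is surjective for every $s\in\bP^1$.
\end{proposition}

\begin{proof}
Let $R_s\subset A(P_s)$ be the image of $A(P)$. Parallel transport identifies the subspaces $R_s$ with one another, so they all have the same dimension. Let $t$ be a point as in Lemma~\ref{lem:spread}. Since $\bP^1$ is simply connected, every class in $H^{2p}(P_t)$ extends to a global section of $R^{2p}\pi_*\bQ$, and the lemma gives $R_t=A(P_t)$. By Proposition~\ref{prop:dimension},
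\[
\dim R_s=\dim R_t=\dim A(P_t)=\dim A(P_s).
\]
Hence $R_s=A(P_s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g\colon\bP^1\to S$ be a morphism, and suppose that $\alpha_{g(x)}$ is algebraic for some $x\in\bP^1$. Apply Proposition~\ref{prop:line} to $P=X\times_S\bP^1$. It gives an algebraic class in $H^{2p}(P)$ restricting to $\alpha_{g(x)}$ on $P_x$. The restrictions of this class to the fibres of $P$ form a section of $g^{-1}R^{2p}f_*\bQ$. That section agrees with the pullback of $\alpha$ at $x$, and hence everywhere. Thus $\alpha$ is algebraic at every point of $g(\bP^1)$.

Since $S$ is chain connected by complete rational curves, it follows that $\alpha_s$ is algebraic for every $s\in S$. In particular, $\alpha$ is algebraic at a point $t$ as in Lemma~\ref{lem:spread}, and the lemma provides the class $\xi$.
\end{proof}

\section{Proofs of Corollaries~\ref{cor:motive} and~\ref{cor:defect}}

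\begin{proof}[Proof of Corollary~\ref{cor:motive}]
Let $Y=X_o$ and $n=\dim Y$. The variety $B$ is simply connected \cite[Chapter~4]{Debarre}, so every local system on it is constant. Consider the smooth projective family $Y\times X\to B$, with fibres $Y\times X_b$. The class of the diagonal in the fibre $Y\times Y$ is algebraic and extends to a global section. By Theorem~\ref{thm:main}, there is an algebraic class
\[
\Gamma\in H^{2n}(Y\times X)\qquad\text{with}\qquad \Gamma|_{Y\times Y}=[\Delta_Y].
\]
Let $\tau_b\colon H^*(Y)\to H^*(X_b)$ be parallel transport. Then $\Gamma|_{Y\times X_b}=(\id\otimes\tau_b)[\Delta_Y]$, and this algebraic correspondence induces $\tau_b$. Exchanging $o$ and $b$ shows that $\tau_b^{-1}$ is algebraic as well. Hence $\fh(X_b)\cong\fh(Y)$.

Next, let $\rho\colon Y\times X\to X$ be the projection and let $\mu=\id\times f\colon Y\times X\to Y\times B$. Both are smooth and projective of relative dimension $n$. Define
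\[
\begin{aligned}
\Phi&\colon H^*(Y\times B)\to H^*(X), & \Phi(x)&=\rho_*(\Gamma\cup\mu^*x),\\
\Phi'&\colon H^*(X)\to H^*(Y\times B), & \Phi'(x)&=\mu_*(\Gamma\cup\rho^*x).
\end{aligned}
\]
These maps preserve degree, are induced by algebraic correspondences, and are linear for right multiplication by $H^*(B)$. Integration along the fibres of $\rho$ and $\mu$ commutes with restriction over $b\in B$. Consequently
\[
\Phi(a\otimes1)|_{X_b}=\tau_b(a),\qquad \Phi'(x)|_{Y\times\{o\}}=x|_Y
\]
for $a\in H^*(Y)$ and $x\in H^*(X)$.

The first identity and the Leray--Hirsch theorem show that $\Phi$ is bijective. The two identities together show that $E=\id-\Phi'\Phi$ maps $H^*(Y)\otimes1$ into $H^*(Y)\otimes H^{>0}(B)$. Being $H^*(B)$-linear, $E$ is nilpotent. Therefore
\[
\Phi^{-1}=(\id+E+E^2+\cdots)\circ\Phi'
\]
is a finite sum of maps induced by algebraic correspondences. This proves that $\fh(X)\cong\fh(Y\times B)=\fh(Y)\otimes\fh(B)$.

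An isomorphism of homological motives identifies both the Hodge classes and the algebraic classes, so it preserves the Hodge conjecture. The Lefschetz standard conjecture for a variety $V$ of dimension $m$ is equivalent to the existence, for each $j\le m$, of an algebraic correspondence inducing a bijection $H^{2m-j}(V)\to H^j(V)$ \cite[\S2]{Kleiman}. This condition is also preserved by the isomorphisms above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:defect}]
Let $V^\vee\subset(\bP^N)^\vee$ be the dual variety and let $S$ be its complement. Since $V^\vee$ has codimension at least $2$, the variety $S$ is simply connected. For $s\in S$, the lines through $s$ that meet $V^\vee$ sweep out a subset of dimension at most $N-1$. Hence any two points of $S$ are joined to a general third point by projective lines contained in $S$, and $S$ is chain connected by complete rational curves.

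Let $I\subset V\times(\bP^N)^\vee$ be the incidence variety, and let $X\subset I$ be the preimage of $S$. Then $X\to S$ is smooth and projective, and its fibres are connected because $\dim V\ge2$. By Theorem~\ref{thm:main}, an algebraic class on a fibre $X_s$ is the restriction of an algebraic class on $X$. Taking closures of cycles, we see that it is the restriction of an algebraic class on $I$.

Now $I\to V$ is a projective bundle whose relative hyperplane class $\ell$ is pulled back from $(\bP^N)^\vee$. By the projective bundle formula for Chow groups, every algebraic class on $I$ has the form $\sum_j a_j\ell^j$ with $a_j\in A(V)$. Since $\ell|_{X_s}=0$, its restriction to $X_s$ is $a_0|_{X_s}$.
\end{proof}

\end{document}
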